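\documentclass[hidelinks,onefignum,onetabnum]{siamart251216}

\usepackage{amsfonts,amssymb,enumitem}
\newsiamremark{remark}{Remark}
\newsiamremark{fact}{Fact}
\newsiamremark{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\Kv}{\mathcal{K}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\Was}{\mathcal{W}}
\newcommand{\gf}{\varphi}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\setlist[enumerate]{label=(\textbf{\alph*}),font=\normalfont\bfseries,leftmargin=0.7cm}

\headers{Strong Gaussian Approximation in High Dimensions}{}
\title{Strong Gaussian Approximation with Optimal Dependence on the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
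\maketitle

\begin{abstract}
We determine the order of the best constant in the multivariate form of Sakhanenko's strong approximation inequality. For every $p\ge2$, independent centered random vectors $X_1,\dots,X_n$ in $\R^d$ can be coupled with independent centered Gaussian vectors $Y_1,\dots,Y_n$ of the same covariances so that
\[
\E\max_{k\le n}\Big\|\sum_{i\le k}(X_i-Y_i)\Big\|^p\le C_p\min\{n,d\}^{p/2-1}\sum_{i\le n}\E\|X_i\|^p .
\]
The constant $C_p$ depends only on $p$, and the factor $\min\{n,d\}^{p/2-1}$ is optimal for all $n$ and $d$. The summands need not be identically distributed, and their covariances may be singular and may vary arbitrarily with $i$. For summands of norm at most one, the error is $\sqrt d$ up to logarithmic factors. The proof splits second-order Taylor remainders along a dyadic tree, majorizes their average by a power of a single random displacement, and uses the envelope associated with that power as a Lyapunov function. To our knowledge, neither the optimal dependence on $d$ nor the validity of the inequality for all $p$ without covariance conditions was known.
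\end{abstract}

\begin{keywords}
strong approximation, Sakhanenko's inequality, high-dimensional invariance principle, Taylor remainder, high-order Moreau envelope, Wasserstein distance.
\end{keywords}

\begin{MSCcodes}
60F17, 60E15, 60G50, 49Q22
\end{MSCcodes}

\section{Introduction}
Strong approximation places a random walk and a Gaussian walk on one probability space so that their whole trajectories are close. It transfers results from Gaussian processes to partial sums, and it underlies much of sequential and nonparametric statistics. On the real line the theory is complete: Koml\'os, Major, and Tusn\'ady \cite{KMT} found the optimal rates for identically distributed summands, and Sakhanenko \cite{Sakhanenko85} extended them to arbitrary independent summands. In high-dimensional applications the constants matter as much as the rates, because the dimension grows with the sample size.

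Let us consider a sequence $X=(X_1,\dots,X_n)$ of independent centered random vectors in $\R^d$ with finite moments of order $p\ge2$. Its \emph{Gaussian counterpart} is a sequence $Y$ of independent centered Gaussian vectors with $\operatorname{Cov}Y_i=\operatorname{Cov}X_i$. The best accuracy of strong approximation is
\begin{equation}\label{eq:D}
\Dist_p(X):=\inf\Big(\E\max_{k\le n}\Big\|\sum_{i\le k}(X_i-Y_i)\Big\|^p\Big)^{1/p},
\end{equation}
where $\|\cdot\|$ is the Euclidean norm and the infimum runs over all couplings of $X$ and $Y$. Let $K_p(n,d)$ be the smallest constant such that every such sequence satisfies
\begin{equation}\label{eq:K}
\Dist_p(X)^p\le K_p(n,d)\sum_{i\le n}\E\|X_i\|^p .
\end{equation}
Sakhanenko's inequality says that $\sup_nK_p(n,1)<\infty$. Two questions arise for $d\ge2$: whether $K_p(n,d)$ is still bounded in $n$, and how it grows with $d$.

Multivariate versions of the dyadic construction of \cite{KMT} were developed by Einmahl \cite{Einmahl89} and Zaitsev \cite{Zaitsev98,Zaitsev01}; see the survey \cite{Zaitsev13}. The closest result to ours is that of G\"otze and Zaitsev \cite{GZ09}. They obtain a bound of the form \eqref{eq:K} when the summands can be grouped into blocks with comparable, well-conditioned covariances. For identically distributed summands, their constant contains a power of the condition number of the covariance and a power of $d$ much larger than $p/2-1$. For $2<p<4$, Einmahl \cite{Einmahl87} proved a tail estimate with a dimension-dependent constant. Mies and Steland \cite{MS23} give bounds that are explicit in $d$, but their rate in $n$ is slower than $n^{1/p}$. Much sharper dependence on $d$ is available for the single sum $X_1+\dots+X_n$ \cite{Bonis20,EMZ20,FK23,Zhai18}. Those couplings do not control the intermediate sums.

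Our argument resembles an idea of Kabgani and Ahookhosh \cite{KA26} from nonconvex optimization. They show that descent of a tensor method does not require a Lipschitz bound on the highest derivative. It is enough that the Taylor remainder be bounded \emph{from above} by a power of the step, and the envelope formed with that power is then a Lyapunov function. Lindeberg's method relies on a Lipschitz bound of the same kind: it estimates each second-order Taylor remainder in absolute value by a multiple of $\|X_i\|^3$, and this limits the rate to $n^{1/3}$. We keep the remainders with their signs and bound only their averaged sum. The bound is a power of one random displacement, and it is absorbed by the decrease of the corresponding envelope.

\subsection{{\bf Contribution}}
The paper has two main parts.
\begin{description}[wide,labelwidth=!,labelindent=0pt]
\item[(i)] \textbf{An averaged descent lemma.}
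For summands of norm at most one, we record the partial sums on a dyadic tree and interpolate between the walk and its Gaussian counterpart. The averaged Taylor remainders act as a displacement of size $\sqrt d$, up to logarithms (Theorem~\ref{thm:descent}). The usual covariance assumptions are replaced by a regression lemma that holds for all covariances (Lemma~\ref{lem:sub}). The envelope turns this estimate into a coupling (Theorem~\ref{thm:bounded}).

\item[(ii)] \textbf{The optimal constant.}
We answer both questions above by proving
\[
c_p\min\{n,d\}^{p/2-1}\le K_p(n,d)\le C_p\min\{n,d\}^{p/2-1}\qquad\forall\,p\ge2,\ n,d\ge1
\]
(Theorem~\ref{thm:main} and Example~\ref{ex:sharp}). For identically distributed summands with $\E\|X_1\|^p\le d^{p/2}$, the error relative to the natural scale $\sqrt{nd}$ is $\mathcal O((d/n)^{1/2-1/p})$, with no logarithmic factor. We also obtain rates in Hilbert space (Corollary~\ref{cor:hilbert}).
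\end{description}

Several ingredients come from earlier work. Dyadic decomposition goes back to \cite{KMT}, and Stein's method was brought to this problem by Chatterjee \cite{Chatterjee12}. Bounding a Wasserstein distance by a velocity obtained from Gaussian integration by parts is the method of Ledoux, Nourdin, and Peccati \cite{LNP15} and of Bonis \cite{Bonis20}; Bonis also uses resampling. The passage from velocities to distances through Hopf--Lax envelopes is due to Kuwada \cite{Kuwada10}, building on \cite{BGL01}. Adding noise at every node of a tree is borrowed from differential privacy \cite{DNPR10}. Our telescoping over scales is modeled on the paraproduct \cite{Bony81}, and the repeated halving in Lemma~\ref{lem:sub} resembles the iterative row sampling of \cite{Cohen15}.

\subsection{{\bf Organization}}
Section~\ref{sec:prelim} fixes the notation and collects the tools. Section~\ref{sec:tree} proves the averaged descent lemma. Section~\ref{sec:coupling} constructs the couplings and shows that the constant is optimal. Section~\ref{sec:conclusion} lists what remains open.

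\section{Preliminaries and notation}\label{sec:prelim}
Absolute constants are denoted by $C$, and positive constants depending only on $p$ by $c_p$ and $C_p$; their values may change between occurrences. For a random vector $\eta$ we write $\|\eta\|_r:=(\E\|\eta\|^r)^{1/r}$. Random operators are measured in the Hilbert--Schmidt norm $\|\cdot\|_\HS$. The operator $u\otimes v$ maps $y$ to $\ip{v}{y}u$, and $\preceq$ is the positive semidefinite order. As in \cite{KA26}, $\Omega^f_{w,2}$ is the second-order Taylor polynomial of $f$ at $w$.

Given a norm $\tn{\cdot}$, we write $\Was_r(U,U')$ for the infimum of $(\E\tn{U-U'}^r)^{1/r}$ over all couplings of the laws of $U$ and $U'$. This infimum is attained, and $\Was_r$ satisfies the triangle inequality \cite[Chapters~4 and~6]{Villani09}. The quantity \eqref{eq:D} is a distance of this type.

\begin{fact}[Rosenthal--Pinelis inequality]\label{fact:ros}
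\cite[Theorem~4.1]{Pinelis94}
If $\eta_1,\dots,\eta_n$ are independent centered random vectors in a separable Hilbert space and $r\ge2$, then
\[
\Big\|\max_{k\le n}\big\|\textstyle\sum_{i\le k}\eta_i\big\|\Big\|_r\le C\sqrt r\Big(\displaystyle\sum_i\E\|\eta_i\|^2\Big)^{1/2}+Cr\Big\|\max_i\|\eta_i\|\Big\|_r .
\]
For Gaussian $\eta_i$ the last term can be omitted, by Doob's inequality and the equivalence of Gaussian moments.
\end{fact}

The next lemma holds in every separable Hilbert space.

\begin{lemma}[Basic rules for $\Dist_p$]\label{lem:rules}
Let $p\ge2$.
\begin{enumerate}
\item If the pairs $(X_i,\hat X_i)$ are independent and centered, then
\[
\Dist_p(X)\le\Dist_p(\hat X)+C_p\Big(\sum_i\E\|X_i-\hat X_i\|^2\Big)^{1/2}+C_p\Big(\sum_i\E\|X_i-\hat X_i\|^p\Big)^{1/p}.
\]
\item If the sequences $X$ and $\hat X$ are independent of each other, then $\Dist_p(X+\hat X)\le\Dist_p(X)+\Dist_p(\hat X)$.
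\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $(Y_i,\hat Y_i)$ be independent centered Gaussian pairs with the covariances of $(X_i,\hat X_i)$. Then $\E\|Y_i-\hat Y_i\|^2=\E\|X_i-\hat X_i\|^2$. Apply Fact~\ref{fact:ros} to $X-\hat X$ and to $Y-\hat Y$, and use the triangle inequality.

(b) Take independent optimal couplings for the two sequences and add them.
\end{proof}

For the rest of this section, $\Hs$ is a finite-dimensional Euclidean space and $\xi$ is a standard Gaussian vector in $\Hs$. Set
\[
\Psi(g):=e^{\ip{g}{\xi}-\|g\|^2/2}-1-\ip{g}{\xi},\qquad g\in\Hs .
\]

\begin{lemma}[Gaussian form of Taylor remainders]\label{lem:gauss}
\begin{enumerate}
\item Let $\Kv\succ0$, let $\gf:\Hs\to\R$ be bounded and Lipschitz, and put $f(w):=\E\gf(w+\Kv^{1/2}\xi)$ and $R_w(y):=f(w+y)-\Omega^f_{w,2}(w+y)$. Then, for all $w,y,b\in\Hs$,
\begin{align}
D^2f(w)[y,b]&=\E\big[\ip{\nabla\gf(w+\Kv^{1/2}\xi)}{b}\,\ip{\Kv^{-1/2}y}{\xi}\big],\label{eq:ibp2}\\
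DR_w(y)[b]&=\E\big[\ip{\nabla\gf(w+\Kv^{1/2}\xi)}{b}\,\Psi(\Kv^{-1/2}y)\big].\label{eq:ibp3}
\end{align}
\item If $r\ge2$ and the vectors $b_i,g_i\in\Hs$ satisfy $\|b_i\|\le\beta$ and $\|g_i\|\le r^{-1/2}$, then
\[
\Big\|\sum_ib_i\Psi(g_i)\Big\|_r\le\beta r\Big\|\sum_ig_i\otimes g_i\Big\|_\HS .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) With $g=\Kv^{-1/2}y$, a change of variables gives
\[
Df(w+y)[b]=\E\big[\ip{\nabla\gf(w+\Kv^{1/2}\xi)}{b}\,e^{\ip{g}{\xi}-\|g\|^2/2}\big].
\]
Differentiating at $y=0$ yields \eqref{eq:ibp2}. Since $DR_w(y)[b]=Df(w+y)[b]-Df(w)[b]-D^2f(w)[y,b]$, identity \eqref{eq:ibp3} follows.

(b) The Ornstein--Uhlenbeck operator with correlation $r^{-1/2}$ maps $\Psi(\sqrt r\,g)$ to $\Psi(g)$. It is a contraction from $L^2$ to $L^r$ \cite{Nelson73}, and this remains true for vector-valued functions because the operator is positive. Moreover, $\E\Psi(g)\Psi(g')=e^{\ip{g}{g'}}-1-\ip{g}{g'}$. With $z_{ij}:=r\ip{g_i}{g_j}\in[-1,1]$ we obtain
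\[
\Big\|\sum_ib_i\Psi(g_i)\Big\|_r^2\le\sum_{i,j}\ip{b_i}{b_j}(e^{z_{ij}}-1-z_{ij})\le\beta^2\sum_{i,j}z_{ij}^2=\beta^2r^2\Big\|\sum_ig_i\otimes g_i\Big\|_\HS^2 .
\]
\end{proof}

We use the high-order Moreau envelope (cf.~\cite{KA26}), taken in a general norm and in the Hopf--Lax parametrization.

\begin{definition}[Power envelope]\label{def:env}
Let $\tn{\cdot}$ be a norm on $\Hs$, let $r\ge2$, and let $\gf$ be bounded and Lipschitz. Set $\gf_0:=\gf$ and
\[
\gf_\tau(x):=\inf_{y\in\Hs}\Big\{\gf(y)+\frac{\tn{x-y}^r}{r\tau^{r-1}}\Big\},\qquad\tau>0 .
\]
\end{definition}

\begin{fact}[Envelope properties]\label{fact:env}
The map $(\tau,x)\mapsto\gf_\tau(x)$ is bounded and Lipschitz on $[0,\infty)\times\Hs$; see \cite[Section~3.3]{Evans10}. For random vectors $U,U'$ with finite $r$th moments and $\tau>0$, Kantorovich duality \cite[Theorem~5.10]{Villani09} reads
\begin{equation}\label{eq:dual}
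\frac{\Was_r(U,U')^r}{r\tau^{r-1}}=\sup_\gf\big\{\E\gf_\tau(U')-\E\gf(U)\big\},
\end{equation}
where $\gf$ ranges over bounded Lipschitz functions.
\end{fact}

\section{Taylor remainders meet the dyadic tree}\label{sec:tree}
Throughout this section, $X_1,\dots,X_n$ are independent and centered, $\|X_i\|\le1$, and $V:=\sum_i\E\|X_i\|^2>0$. We write the derivative along an interpolation as a sum of Taylor remainders, and we split each remainder over the levels of a tree. The piece belonging to a node moves only nearby coordinates. It involves only about $d$ Gaussian directions, however many summands the node contains.

\subsection{The tree and the interpolation}
Split $\{1,\dots,n\}$ into consecutive blocks, closing a block as soon as the sum of $\E\|X_i\|^2$ over it reaches $d$. There are at most $1+V/d$ blocks, and this sum is at most $2d$ in each. Let $h$ be the least integer with $N:=2^{h-1}\ge1+V/d$, and add empty blocks to have exactly $N$. Then
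\begin{equation}\label{eq:h}
2\le h\le2+\log_2(1+V/d),\qquad V\le Nd .
\end{equation}
The blocks, in order, are the leaves of a complete binary tree $\mathcal T$ with $h$ levels and fewer than $2^h$ nodes. We write $i\in I$ if the block of $i$ is the node $I$ or a descendant of it. Each index belongs to exactly $h$ nodes.

Let $\Hs:=(\R^d)^{\mathcal T}$, with its Euclidean norm $\|\cdot\|$ and the second norm
\[
\tn{w}:=\max_{I\in\mathcal T}\|w_I\| .
\]
Define $a(i,x)\in\Hs$ by $a(i,x)_I=x$ if $i\in I$ and $a(i,x)_I=0$ otherwise, so that $\|a(i,x)\|^2=h\|x\|^2$. Put
\[
a_i:=a(i,X_i),\qquad A:=\sum_ia_i,\qquad\Cv:=\operatorname{Cov}A=\sum_i\E\,a_i\otimes a_i .
\]
Thus $A_I=\sum_{i\in I}X_i$.

Fix $r\ge h$ and set $\sigma^2:=8rh$. Let $X'$ be an independent copy of $X$; a prime indicates that $X_i$ is replaced by $X_i'$. Let $\xi$ be a standard Gaussian vector in $\Hs$, independent of $(X,X')$. For $s\in(0,1]$ define
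\begin{equation}\label{eq:W}
t:=\sqrt{1-s},\qquad\Kv_s:=s\Cv+\sigma^2\mathrm{Id},\qquad W_s:=tA+\Kv_s^{1/2}\xi .
\end{equation}

\begin{lemma}[Derivative as a sum of remainders]\label{lem:deriv}
Let $\gf$ be bounded and Lipschitz, let $s\in(0,1)$, and let $f$ and $R_w$ be as in Lemma~\ref{lem:gauss} with $\Kv=\Kv_s$. Then
\begin{multline}\label{eq:deriv}
\frac{d}{ds}\E\gf(W_s)=\frac14\sum_i\E\big(D^2f(tA)[a_i',a_i']-D^2f(tA)[a_i,a_i]\big)\\
-\frac1{2t^2}\sum_i\E R_{tA}\big(t(a_i'-a_i)\big).
\end{multline}
\end{lemma}
\begin{proof}
All derivatives of $f$ below are taken at $tA$. By the heat equation and the chain rule,
\[
\frac{d}{ds}\E\gf(W_s)=\sum_i\E\Big(-\frac1{2t}Df[a_i]+\frac12D^2f[a_i',a_i']\Big).
\]
The vectors $A$ and $A+a_i'-a_i$ have the same law, and $a_i'$ is centered and independent of $X$. Hence
\begin{align*}
0&=\E\big(f(tA+t(a_i'-a_i))-f(tA)\big)\\
&=\E\Big(-tDf[a_i]+\frac{t^2}2\big(D^2f[a_i,a_i]+D^2f[a_i',a_i']\big)+R_{tA}(t(a_i'-a_i))\Big).
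\end{align*}
Eliminating $\E Df[a_i]$ gives \eqref{eq:deriv}.
\end{proof}

\subsection{Low-rank substitutes}
At each node we replace $a_i$ by a vector that forgets where $i$ lies inside the node. For identically distributed summands, one can spread $X_i$ evenly over the node. For general covariances the analogue is linear regression, but the regression vectors may be very long. The next lemma avoids this by regressing repeatedly.

\begin{lemma}[Bounded low-rank substitutes]\label{lem:sub}
For every node $I$ and every $i\in I$ there is a random vector $c_{I,i}\in\Hs$, which is a Borel function of $X_i$, with the following properties.
\begin{enumerate}
\item $c_{I,i}-a_i$ vanishes at every node that is not a strict descendant of $I$. In particular, $c_{I,i}=a_i$ if $I$ is a leaf.
\item $\|c_{I,i}\|^2\le2h$.
\item For $s\in(0,1]$, the operator $M_I:=\sum_{i\in I}\E\,(\Kv_s^{-1/2}c_{I,i})\otimes(\Kv_s^{-1/2}c_{I,i})$ satisfies
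\[
\tr M_I\le2hd/s,\qquad\|M_I\|_\HS\le2h\sqrt d/s .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Equip $E_0:=\{(i,x):i\in I,\ \|x\|\le1\}$ with the finite measure $\Lambda:=\sum_{i\in I}\delta_i\otimes\operatorname{Law}(X_i)$. For a Borel set $E\subseteq E_0$, let $\Pi_E$ be the orthogonal projection in $L^2(E,\Lambda)$ onto the span of the $d$ coordinate functions of $x$. Applying it to each coordinate of $a=a(i,x)$ gives a function $\Pi_Ea$ on $E$ that is linear in $x$. It therefore takes values in a subspace of dimension at most $d$.

At a node that is not a strict descendant of $I$, the component of $a$ is either identically $x$ or identically $0$ on $E_0$. The projection leaves such components unchanged. Since projections do not increase norms, $\int_E\ip{y}{\Pi_Ea}^2d\Lambda\le\int_E\ip{y}{a}^2d\Lambda$ for all $y\in\Hs$. Consequently,
\begin{equation}\label{eq:proj}
\int_E\Pi_Ea\otimes\Pi_Ea\,d\Lambda\preceq\Cv,\qquad\int_E\|\Pi_Ea\|^2d\Lambda\le h\int_E\|x\|^2d\Lambda .
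\end{equation}
For $l=0,\dots,h-1$, define
\[
E_{l+1}:=\big\{(i,x)\in E_l:\ \|(\Pi_{E_l}a)(i,x)\|^2>2h\|x\|^2\big\}.
\]
By \eqref{eq:proj}, $\int_{E_{l+1}}\|x\|^2d\Lambda\le\frac12\int_{E_l}\|x\|^2d\Lambda$. Hence $\int_{E_h}\|x\|^2d\Lambda\le2^{-h}V\le d$.

Set $c:=\Pi_{E_l}a$ on $E_l\setminus E_{l+1}$ for $l<h$, set $c:=a$ on $E_h$, and let $c_{I,i}:=c(i,X_i)$. Assertions (a) and (b) hold almost surely by construction.

For (c), write $\int c\otimes c\,d\Lambda=Q_0+\dots+Q_h$ according to these $h+1$ pieces. Each $Q_l$ satisfies $0\preceq Q_l\preceq\Cv$. Moreover, $Q_l$ has rank at most $d$ for $l<h$, and $\tr Q_h\le hd$. Thus $\tilde Q_l:=\Kv_s^{-1/2}Q_l\Kv_s^{-1/2}\preceq s^{-1}\mathrm{Id}$. Its trace is at most $d/s$: for $l<h$ by the rank bound, and for $l=h$ because $\tr\tilde Q_h\le hd/\sigma^2\le d$. It follows that $\|\tilde Q_l\|_\HS\le\sqrt d/s$, and summing over $l$ proves (c).
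\end{proof}

\subsection{The averaged descent lemma}
We can now represent the right-hand side of \eqref{eq:deriv} by one displacement that serves all test functions.

\begin{theorem}[Averaged descent lemma]\label{thm:descent}
For every $s\in(0,1)$ there is a random vector $v_s\in\Hs$, depending only on $(X,X',\xi)$, such that
\begin{equation}\label{eq:vel}
\frac{d}{ds}\E\gf(W_s)=\E\ip{\nabla\gf(W_s)}{v_s}
\end{equation}
for every bounded Lipschitz $\gf$, and
\begin{equation}\label{eq:m}
\big(\E\tn{v_s}^r\big)^{1/r}\le m(s):=Crh^{5/2}\sqrt d/s .
\end{equation}
\end{theorem}
\begin{proof}
\emph{Step 1: telescoping.} Let $\hat I$ denote the parent of $I$, with the convention $c_{\hat I,i}:=0$ when $I$ is the root. For $i\in I$ and $\theta\in[0,1]$, put
\[
b_{I,i}:=c_{I,i}-c_{\hat I,i},\qquad g_{I,i}(\theta):=\Kv_s^{-1/2}\big(c_{\hat I,i}+\theta b_{I,i}\big).
\]
As $I$ runs through the nodes containing $i$, from the root to the leaf, the segments $[c_{\hat I,i},c_{I,i}]$ form a polygonal path from $0$ to $a_i$. In the same way, the points $t(c_{I,i}'-c_{I,i})$ are the vertices of a path from $0$ to $t(a_i'-a_i)$.

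In \eqref{eq:deriv}, integrate the derivative of $y\mapsto D^2f(tA)[y,y]$ along the first path and along its primed copy. Integrate the derivative of $R_{tA}$ along the second path. Both functions vanish at $0$. Applying \eqref{eq:ibp2} and \eqref{eq:ibp3} conditionally on $(X,X')$, we obtain \eqref{eq:vel} with
\[
v_s:=\sum_{I\in\mathcal T}v^I,\qquad v^I:=\int_0^1\Big(\frac12\Gamma_{I,\theta}\,\xi-\frac1{2t}\sum_{i\in I}\bar b_{I,i}\,\Psi\big(t\bar g_{I,i}(\theta)\big)\Big)d\theta ,
\]
where $\bar b:=b'-b$, $\bar g:=g'-g$, and
\[
\Gamma_{I,\theta}:=\sum_{i\in I}\big(b_{I,i}'\otimes g_{I,i}'(\theta)-b_{I,i}\otimes g_{I,i}(\theta)\big).
\]

\emph{Step 2: one node.} Fix $I$ and $\theta$, and drop them from the notation. By Lemma~\ref{lem:sub}(b) and the choice of $\sigma$,
\[
\|b_i\|\le2\sqrt{2h},\qquad\|g_i\|\le\frac{\sqrt{2h}}{\sigma}=\frac1{2\sqrt r}.
\]
By convexity, $M:=\sum_{i\in I}\E\,g_i\otimes g_i\preceq(1-\theta)M_{\hat I}+\theta M_I$, where $M_{\hat I}:=0$ for the root. Hence $M$ obeys both bounds of Lemma~\ref{lem:sub}(c).

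The summands of $\Gamma$ are independent and centered. Their norms are at most $C\sqrt{h/r}$, and their second moments add up to at most $Ch\tr M$. Fact~\ref{fact:ros} gives $\|\Gamma\|_r\le Ch\sqrt{rd/s}$. Conditionally on $(X,X')$, the vector $\Gamma\xi$ is Gaussian with second moment $\|\Gamma\|_\HS^2$. Therefore
\begin{equation}\label{eq:first}
\|\Gamma\xi\|_r\le C\sqrt r\,\|\Gamma\|_r\le Crh\sqrt{d/s}.
\end{equation}

Next, let $\bar M:=\sum_{i\in I}\bar g_i\otimes\bar g_i$. Since $g_i$ and $g_i'$ are independent and have the same law, $\E\bar M\preceq2M$. The summands of $\bar M$ are independent and have norm $\|\bar g_i\|^2\le1/r$, and $\sum_i\E\|\bar g_i\|^4\le2\tr M/r$. Fact~\ref{fact:ros}, applied to $\bar M-\E\bar M$, yields
\[
\|\bar M\|_r\le2\|M\|_\HS+C\sqrt{\tr M}+C\le Ch\sqrt d/s .
\]
We apply Lemma~\ref{lem:gauss}(b) conditionally on $(X,X')$, with $\beta=4\sqrt{2h}$, and get
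\begin{equation}\label{eq:second}
\Big\|\frac1{2t}\sum_{i\in I}\bar b_i\Psi(t\bar g_i)\Big\|_r\le\frac{\beta rt^2}{2t}\|\bar M\|_r\le Crh^{3/2}\sqrt d/s .
\end{equation}
By \eqref{eq:first}, \eqref{eq:second}, and Minkowski's inequality, $\|v^I\|_r\le Crh^{3/2}\sqrt d/s$.

\emph{Step 3: all nodes.} If $I$ is not the root, Lemma~\ref{lem:sub}(a) shows that $b_{I,i}$ and $b'_{I,i}$ vanish outside the strict descendants of $\hat I$. So does $v^I$. At a given node, $v^I$ can thus be nonzero only if $I$ is the root or a child of a strict ancestor of that node. There are at most $2h$ such $I$, and hence $\tn{v_s}\le2h\max_I\|v^I\|$. Since $|\mathcal T|\le2^h\le2^r$,
\[
\big(\E\tn{v_s}^r\big)^{1/r}\le2h\Big(\sum_I\E\|v^I\|^r\Big)^{1/r}\le4h\max_I\|v^I\|_r ,
\]
which proves \eqref{eq:m}.
\end{proof}

\section{Envelope, coupling, and the optimal constant}\label{sec:coupling}
We first turn Theorem~\ref{thm:descent} into a coupling for bounded summands. We then pass to finite moments and prove sharpness.

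\subsection{Bounded summands: Envelope-based analysis}
We keep the notation of Section~\ref{sec:tree}. Envelopes and the distance $\Was_r$ refer to the norm $\tn{\cdot}$.

\begin{proposition}[The envelope is a Lyapunov function]\label{prop:lyap}
Let $s_0\in(0,1)$ and $\tau(s):=\int_{s_0}^sm(u)\,du$. For every bounded Lipschitz $\gf$, the function
\[
s\mapsto\E\gf_{\tau(s)}(W_s)-\tau(s)/r
\]
is nonincreasing on $[s_0,1]$. Consequently, $\Was_r(W_{s_0},W_1)\le\tau(1)$.
\end{proposition}
\begin{proof}
For $\tau,\eta>0$ and $z,w\in\Hs$, convexity of $\tn{\cdot}^r$ gives
\[
\frac{\tn{z+\eta w}^r}{(\tau+\eta)^{r-1}}\le\frac{\tn{z}^r}{\tau^{r-1}}+\eta\tn{w}^r .
\]
Hence $\gf_{\tau+\eta}(x+\eta w)\le\gf_\tau(x)+\eta\tn{w}^r/r$. At almost every $(\tau,x)$ the envelope is jointly differentiable, and there
\begin{equation}\label{eq:HJ}
\partial_\tau\gf_\tau(x)+\ip{\nabla\gf_\tau(x)}{w}\le\frac1r\tn{w}^r\qquad\forall\,w\in\Hs .
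\end{equation}

The law of $W_s$ is a mixture of nondegenerate Gaussian laws with bounded centers. As an element of $L^1(\Hs)$, its density is continuous on $[s_0,1]$ and continuously differentiable on $[s_0,1)$. By Fact~\ref{fact:env}, the function $\Phi(s):=\E\gf_{\tau(s)}(W_s)$ is therefore continuous on $[s_0,1]$ and locally Lipschitz on $[s_0,1)$. Apply \eqref{eq:vel} to $\gf_{\tau(s)}$, then \eqref{eq:HJ} with $w=v_s/m(s)$, and then \eqref{eq:m}. For almost every $s$,
\[
\Phi'(s)=m(s)\,\E\Big[\partial_\tau\gf_{\tau(s)}(W_s)+\Big\langle\nabla\gf_{\tau(s)}(W_s),\frac{v_s}{m(s)}\Big\rangle\Big]\le\frac{m(s)}r\,\frac{\E\tn{v_s}^r}{m(s)^r}\le\frac{m(s)}r .
\]
This proves the monotonicity. In particular, $\E\gf_{\tau(1)}(W_1)-\E\gf(W_{s_0})\le\tau(1)/r$, and \eqref{eq:dual} gives the last assertion.
\end{proof}

\begin{theorem}[Strong approximation of bounded summands]\label{thm:bounded}
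Let $\lambda>0$, and let $X_1,\dots,X_n$ be independent centered random vectors in $\R^d$ with $\|X_i\|\le\lambda$. Put $V:=\sum_i\E\|X_i\|^2$. Then, for every $p\ge2$,
\[
\Dist_p(X)\le Cp\,\lambda\sqrt d\,\Big(2+\log_2\Big(1+\frac V{d\lambda^2}\Big)\Big)^{11/2}.
\]
\end{theorem}
\begin{proof}
We may assume $\lambda=1$ and $V>0$. Take $r:=\max\{p,h\}$ and $s_0:=1/N$. Let $Y$ be the Gaussian counterpart of $X$, and let $G:=\sum_ia(i,Y_i)$, which has covariance $\Cv$. Let $Z\sim N(0,\sigma^2\mathrm{Id})$. When $A$, $G$, and $Z$ are independent, $W_s$ has the law of $tA+\sqrt s\,G+Z$.

Fact~\ref{fact:ros} at each node, together with $|\mathcal T|^{1/r}\le2$ and \eqref{eq:h}, gives
\[
\big\|\,\tn{A}\,\big\|_r+\big\|\,\tn{G}\,\big\|_r\le Cr\sqrt{Nd},\qquad\big\|\,\tn{Z}\,\big\|_r\le C\sigma\sqrt{rd}\le Cr\sqrt{hd}.
\]
Since $1-\sqrt{1-s_0}\le\sqrt{s_0}=N^{-1/2}$, it follows that
\[
\Was_r(A,W_{s_0})+\Was_r(W_1,G)\le Cr\sqrt{hd}.
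\]
Proposition~\ref{prop:lyap} gives $\Was_r(W_{s_0},W_1)\le Crh^{5/2}\sqrt d\,\ln N$. Hence
\[
\Was_r(A,G)\le Crh^{7/2}\sqrt d .
\]
Take an optimal coupling of $A$ and $G$. Sample $X$ from its conditional law given $A$, and sample $Y$ from its conditional law given $G$.

Every set $\{1,\dots,k\}$ is a disjoint union of at most $h$ nodes and an initial segment of one block. The nodes contribute at most $h\tn{A-G}$ to $\|\sum_{i\le k}(X_i-Y_i)\|$. Within a fixed block, the maximal partial sums of $X$ and of $Y$ have $L^r$ norm at most $Cr\sqrt d$, by Fact~\ref{fact:ros}. Taking the maximum over the blocks costs a factor $N^{1/r}\le2$. Thus $\Dist_p(X)\le Crh^{9/2}\sqrt d$, and the claim follows from $r\le ph$ and \eqref{eq:h}.
\end{proof}

\subsection{Summands with finite moments}
The logarithms in Theorem~\ref{thm:bounded} disappear under a moment assumption. We split each summand into independent pieces of dyadic sizes. The largest pieces have small total variance, so their logarithm is bounded. For the smaller pieces, the logarithm is dominated by the size.

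\begin{theorem}[Multivariate Sakhanenko inequality]\label{thm:main}
Let $p\ge2$, and let $X_1,\dots,X_n$ be independent centered random vectors in $\R^d$ with finite $p$th moments. Then
\[
\Dist_p(X)^p\le C_p\min\{n,d\}^{p/2-1}\sum_{i\le n}\E\|X_i\|^p .
\]
\end{theorem}
\begin{proof}
Put $\mu_i:=\E\|X_i\|^p$ and $\rho_i:=\mu_i^{1/p}$, so that $\E\|X_i\|^2\le\rho_i^2$. Lemma~\ref{lem:rules}(a) with $\hat X=0$ and H\"older's inequality give $\Dist_p(X)^p\le C_pn^{p/2-1}\sum_i\mu_i$. It remains to prove the bound with $d^{p/2-1}$. We discard the summands that vanish and rescale so that $\sum_i\mu_i=d$. The claim becomes
\begin{equation}\label{eq:goal}
\Dist_p(X)\le C_p\sqrt d .
\end{equation}

\emph{Step 1: independent pieces.} We construct independent centered pairs $(X_i,\hat X_i)$ such that
\begin{equation}\label{eq:close}
\E\|X_i-\hat X_i\|^2+\E\|X_i-\hat X_i\|^p\le C_p\mu_i .
\end{equation}
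If $\rho_i^2>1/2$, set $\hat X_i:=0$. Then \eqref{eq:close} holds because $\rho_i^2=\mu_i\rho_i^{2-p}\le C_p\mu_i$.

Suppose that $\rho_i^2\le1/2$. Let $j_i\ge0$ be the largest integer with $2^{-pj_i}\ge2\rho_i^2$. Markov's inequality gives
\begin{equation}\label{eq:pi}
\pi_i:=\Prob(\|X_i\|>2^{-j_i})\le\mu_i2^{pj_i}\le\tfrac12\rho_i^{p-2}\le\tfrac12 .
\end{equation}
Partition $\R^d$ into the sets
\begin{gather*}
B_{-1}:=\{\|x\|>1\},\qquad B_{j_i}:=\{\|x\|\le2^{-j_i}\},\\
B_j:=\{2^{-j-1}<\|x\|\le2^{-j}\}\quad(0\le j<j_i).
\end{gather*}
For $-1\le j\le j_i$, let $U_j$ have the law of $X_i$ conditioned on $X_i\in B_j\cup\dots\cup B_{j_i}$. Take these vectors independent, and put $P_{i,j}:=U_j\mathbf 1\{U_j\in B_j\}$. Each conditioning event has probability at least $1/2$, so
\begin{equation}\label{eq:piece}
\E\|P_{i,j}\|^k\le2\,\E\big[\|X_i\|^k\mathbf 1\{X_i\in B_j\}\big],\qquad k\in\{2,p\}.
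\end{equation}

Let $\kappa$ be the first $j$ with $U_j\in B_j$; it exists because $U_{j_i}\in B_{j_i}$. By induction on $j$, $\Prob(\kappa\ge j)=\Prob(X_i\in B_j\cup\dots\cup B_{j_i})$. Hence $P_{i,\kappa}$ has the law of $X_i$, and we realize $X_i$ as $P_{i,\kappa}$. Define
\[
\hat X_i:=\sum_{j=0}^{j_i}(P_{i,j}-\E P_{i,j}).
\]
Then $X_i-\hat X_i=\Delta_i-\E\Delta_i$, where $\Delta_i:=P_{i,-1}-\sum_{j>\kappa}P_{i,j}$.

The term $P_{i,-1}$ has the law of $X_i\mathbf 1\{\|X_i\|>1\}$, so its moments of orders $2$ and $p$ are at most $\mu_i$. For the other term, let $\Theta:=\sum_{j\ge0}\|P_{i,j}\|$. The pieces have dyadic sizes, so $\Theta\le4\max_{j\ge0}\|P_{i,j}\|$. By \eqref{eq:piece}, $\E\Theta^k\le2\cdot4^k\rho_i^k$ for $k\in\{2,p\}$. The event $\{\kappa=j\}$ is independent of the pieces with index larger than $j$, and $\Prob(\kappa<j_i)=\pi_i$. Therefore
\[
\E\Big\|\sum_{j>\kappa}P_{i,j}\Big\|^k\le\pi_i\,\E\Theta^k\le2\cdot4^k\pi_i\rho_i^k\le C_p\mu_i,\qquad k\in\{2,p\}.
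\]
The last step uses $\pi_i\le\rho_i^{p-2}/2$ for $k=2$ and $\pi_i\le1/2$ for $k=p$. This proves \eqref{eq:close}.

We carry out the construction independently for each $i$. Lemma~\ref{lem:rules}(a) then yields
\begin{equation}\label{eq:red}
\Dist_p(X)\le\Dist_p(\hat X)+C_p\sqrt d .
\end{equation}

\emph{Step 2: summation over sizes.} For $j\ge0$, let $X^{(j)}$ be the sequence $(P_{i,j}-\E P_{i,j})_{i\le n}$, with a zero entry wherever $P_{i,j}$ is undefined. These sequences are independent, only finitely many are nonzero, and $\hat X=\sum_jX^{(j)}$. The entries of $X^{(j)}$ have norm at most $\lambda_j:=2^{1-j}$.

We bound the variances by \eqref{eq:piece}. If $j<j_i$, then $\E\|P_{i,j}\|^2\le2\cdot2^{(j+1)(p-2)}\mu_i$. If $j=j_i$, maximality of $j_i$ gives $\rho_i^{-2}<2^{1+p(j+1)}$, and hence
\[
\E\|P_{i,j}\|^2\le2\rho_i^2=2\mu_i\rho_i^{2-p}\le2\mu_i\big(2^{1+p(j+1)}\big)^{(p-2)/2}.
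\]
In both cases $\E\|P_{i,j}\|^2\le2^{p^2(j+1)}\mu_i$. The total variance $V_j$ of $X^{(j)}$ thus satisfies
\[
\frac{V_j}{d\lambda_j^2}\le2^{(p^2+2)(j+1)} .
\]
Theorem~\ref{thm:bounded} and Lemma~\ref{lem:rules}(b) give
\[
\Dist_p(\hat X)\le\sum_{j\ge0}\Dist_p(X^{(j)})\le C_p\sqrt d\sum_{j\ge0}2^{-j}(j+1)^{11/2}\le C_p\sqrt d .
\]
Together with \eqref{eq:red}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Sharpness and infinite dimensions}
The constant in Theorem~\ref{thm:main} has the right order for every pair $(n,d)$, already for symmetric identically distributed summands.

\begin{example}[Optimality of the constant]\label{ex:sharp}
Let $k:=\min\{n,d\}$. Let each $X_i$ be uniform on $\{\pm e_1,\dots,\pm e_k\}$ with probability $k/n$, and zero otherwise. Then $\sum_i\E\|X_i\|^p=k$. The sum $\sum_iX_i$ lies in $\mathbb Z^k$, whereas $T:=\sum_iY_i$ is a standard Gaussian vector in $\R^k$. Under every coupling, Jensen's inequality gives
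\[
\E\Big\|\sum_i(X_i-Y_i)\Big\|^p\ge\big(\E\operatorname{dist}(T,\mathbb Z^k)^2\big)^{p/2}=(c_0k)^{p/2},
\]
where $c_0>0$ is the mean squared distance of a standard normal variable from $\mathbb Z$. Hence $K_p(n,d)\ge c_0^{p/2}\min\{n,d\}^{p/2-1}$. The same example shows that the factor $\sqrt d$ in Theorem~\ref{thm:bounded} is necessary.
\end{example}

G\"otze and Zaitsev \cite{GZ11} studied strong approximation in Hilbert space by projecting onto leading eigenspaces. The same projection can be combined with Theorem~\ref{thm:main}, and no lower bound on the eigenvalues is then needed.

\begin{corollary}[Rates in Hilbert space]\label{cor:hilbert}
Let $p\ge2$, and let $X_1,\dots,X_n$ be independent copies of a centered random vector in a separable Hilbert space with $\|X_1\|_p<\infty$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of its covariance. Then
\[
\Dist_p(X)\le C_p\inf_{d\ge1}\Big\{d^{1/2-1/p}n^{1/p}\|X_1\|_p+\Big(n\sum_{j>d}\lambda_j\Big)^{1/2}\Big\}.
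\]
In particular, if $\lambda_j=\mathcal O(j^{-\alpha})$ with $\alpha>1$, then $\Dist_p(X)=\mathcal O\big(n^{(p+2\alpha-4)/(2p\alpha-4)}\big)$.
\end{corollary}
\begin{proof}
Let $\hat X_i$ be the projection of $X_i$ onto the first $d$ eigenvectors. Apply Lemma~\ref{lem:rules}(a), and bound $\Dist_p(\hat X)$ by Theorem~\ref{thm:main}. For the last assertion, take $d=\lceil n^{(p-2)/(p\alpha-2)}\rceil$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
Sakhanenko's inequality holds in $\R^d$ for every $p\ge2$ without assumptions on the covariances, and its best constant has order $\min\{n,d\}^{p/2-1}$. The proof majorizes averaged Taylor remainders by a power and lets the corresponding envelope absorb them, which resembles the principle of \cite{KA26}.

Two points remain open. We have not optimized the dependence of $C_p$ on $p$, and our coupling depends on $p$. In addition, Theorem~\ref{thm:bounded} is optimal in $d$ only up to logarithms. In fixed dimension and with well-conditioned covariances, it is weaker than the single logarithm of \cite{KMT,Zaitsev98,Zaitsev01}. We do not know whether the factor $\sqrt d$ and a single logarithm can be attained together.

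\end{document}
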